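# The Kesten–Stigum Threshold for Communication in Distributed Graph Clustering

Claude

*Autonomous unpublished manuscript*

## Abstract

A graph with pronounced clusters can be clustered with $\tilde O(ns)$ bits of communication when its edges are stored at $s$ sites. We determine how weak the clusters may become before this stops being possible. Consider the stochastic block model with $n$ vertices, a fixed number of communities, average degree $d\ge\log^3n$ and signal-to-noise ratio $\rho$, and let the edges be distributed at random.

Above the Kesten–Stigum threshold $\rho=1$, finding a partition correlated with the communities takes $\tilde\Theta(ns)$ bits for $s\le d/\log^2 n$, with or without a broadcast channel. Below the threshold it takes $\Omega(nd)$ bits once $s$ exceeds a constant, so sending the whole graph is optimal up to a logarithmic factor. This lower bound is unconditional. It allows any number of rounds and unlimited local computation, and it covers the range where centralized exhaustive search succeeds.

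It follows that the same threshold governs multi-pass streaming. It also follows that, for large fixed $k$, finding a $(1+\varepsilon)$-approximate $k$-way normalized cut requires $\Omega(n/\varepsilon^2)$ bits, which spectral sparsifiers attain up to logarithmic factors.

## 1 Introduction

Graph clustering asks for a partition of the vertices into groups with few edges between them. When the edges are held by different sites, one would like a partition as good as a centralized algorithm could find, at a much lower cost than collecting the graph.

Chen, Sun, Woodruff and Zhang [CSWZ16] studied this question in two models. In the *message passing* model each of $s$ sites has a private channel to a coordinator. In the *blackboard* model every message is seen by everyone. Their protocols use $\tilde O(ns)$ and $\tilde O(n+s)$ bits respectively, where $\tilde O$ hides polylogarithmic factors. Both build a constant-factor spectral sparsifier, which is enough under their assumption that the clusters are very well separated. This leaves open what happens when the clusters are faint.

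The standard model of faint clusters is the stochastic block model. Its difficulty is measured by a signal-to-noise ratio $\rho$, and spectral methods work when $\rho$ exceeds the Kesten–Stigum threshold $1$. With $q$ communities, exhaustive search works down to $\rho$ of order $(\ln q)/q$. Decelle, Krzakala, Moore and Zdeborová [DKMZ11] conjectured that no efficient algorithm works below the threshold. We prove this when efficiency is measured by communication, or by memory and passes.

### 1.1 Our contributions

Fix $q$ and $\rho$, let $\log^3n\le d\le n/2$, and give each edge to a random site. In both models, a partition that has constant correlation with the communities costs the following number of bits.

| Regime | Communication | Reference |
|---|---|---|
| $\rho>1$ and $s\le d/\log^2n$ | $\tilde\Theta(ns)$ | Theorems 3.1 and 3.3 |
| $\rho<1$ and $s\ge s_0$ | $\Omega(nd)$ | Theorem 4.1 |

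The second row is the main result. It is tight up to a logarithmic factor when $C_0(\ln q)/q\le\rho<1$ and $s\le nd$, where $C_0$ is an absolute constant (Lemma 5.1). For dense graphs and a large constant number of sites, the cost thus jumps from $\tilde\Theta(n)$ to $\tilde\Theta(n^2)$ exactly at $\rho=1$. The first row shows that broadcast, which saves a factor of $s$ for well-separated clusters, saves only logarithmic factors here.

We derive two consequences. Below the threshold, a streaming algorithm needs memory times passes $\Omega(nd)$, even in random order (Corollary 4.6). Above it, $O(\log n)$ passes and $O(n\log n)$ bits suffice. For worst-case graphs, a $(1+\varepsilon)$-approximate normalized cut costs $\Omega(n/\varepsilon^2)$ bits however many rounds are used (Theorem 5.2). Interaction therefore cannot improve on sparsification by more than logarithmic factors.

The proof of the main result examines one vertex at a time. What the transcript says about the label of $v$ is governed by what it says about the product of row $v$ of the adjacency matrix with the labels. We show that, with $o(nd)$ bits, the sites can do no better than multiply their rows by one common estimate of the labels. Such a multiplication scales the squared correlation $m$ by $\rho$, which gives $m\le\rho m+o(1)$. This inequality is valid only while little is known about the labels. We enforce that condition by halting the protocol at a random level of information.

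Our bounds concern finding a partition, and we do not treat the problem of testing whether communities exist. The constant $s_0$ depends on $q$, $\rho$ and the target correlation. Some such condition is needed, since one site with a large share of the edges could search exhaustively on its own.

### 1.2 Related work

Efficient recovery above the threshold is due to [Mas14, MNS18, AS18], and recovery below it by exhaustive search to [AS18, BMNN16]. Our protocol for $\rho>1$ is the power method, analyzed through the known outlier transition [BN11, NN12].

Evidence for hardness below the threshold has come from restricted classes of algorithms. These include low-degree polynomials [HS17, SW25], semidefinite programs [BMR21] and, in related Gaussian models, first-order methods [CMW20]. Communication lower bounds for statistical estimation appear in [BGM+16, HOW18], and for planted clique and related problems in [RWYZ21]. Lemma 3.2 and Theorem 3.3 follow the approach of [BGM+16, HOW18] of summing information over sites. We also use the pinning method of [Mon08, RT12]. To our knowledge, no earlier communication or streaming lower bound identifies the Kesten–Stigum threshold.

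An $\Omega(n/\varepsilon^2)$ bound is known for sketches that must answer every cut query [ACK+16, CKST19]. It does not apply to an interactive protocol that has to find only one good partition. For the dependence on $\varepsilon$ in distributed Euclidean clustering, see [CWWZ26].

## 2 Preliminaries

We write $|\cdot|$ for the Euclidean or Frobenius norm, $\|\cdot\|$ for the operator norm, and $\|Y\|_r=(\mathbb E|Y|^r)^{1/r}$. Information is measured in nats, and $D$ denotes Kullback–Leibler divergence. Hidden constants may depend on $q$ and $\rho$.

### 2.1 The stochastic block model

Choose $e_1,\dots,e_q\in\mathbb R^{q-1}$ with $\langle e_a,e_b\rangle=q\mathbf 1[a=b]-1$. Then $\sum_ae_a=0$ and $\frac1q\sum_ae_ae_a^\top=I$. If $\nu,\nu'$ are distributions on these vectors with means $\bar\nu,\bar\nu'$, then $|\bar\nu|^2$ is the $\chi^2$-divergence of $\nu$ from uniform. Together with Pinsker's inequality, this gives
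$$D(\nu\,\|\,\mathrm{unif})\le|\bar\nu|^2,\qquad |\bar\nu-\bar\nu'|^2\le 2q\,D(\nu\,\|\,\nu').\tag{1}$$

Let $\log^3n\le d\le n/2$, and put $p=d/n$, $\theta=\sqrt\rho$ and $\lambda=\theta\sqrt{(1-p)/d}$. Each vertex $v\in[n]$ has an independent uniform label $x_v\in\{e_1,\dots,e_q\}$. We view $x$ as an $n\times(q-1)$ matrix and call its law $\mu$. Given $x$, each pair $vw$ is an edge independently with probability
$$p_{vw}=p\,(1+\lambda\langle x_v,x_w\rangle).$$
Thus $\rho=d\lambda^2/(1-p)$ is the usual signal-to-noise ratio.

Let $A$ be the adjacency matrix. Define matrices with zero diagonal by
$$W_{vw}=\frac{A_{vw}-p}{\sqrt{d(1-p)}},\qquad Z=W-\mathbb E[W\mid x].$$
Then $\mathbb E[W_{vw}\mid x]=\theta\langle x_v,x_w\rangle/n$ for $v\ne w$. Given $x$, the entries of $Z$ above the diagonal are independent and centered, with size $O(d^{-1/2})$ and variance $(1+O(\lambda))/n$.

The *overlap* of a partition into at most $q$ nonempty parts $U_j$ is
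$$\mathrm{ov}=\frac1n\sum_j\frac1{|U_j|}\Big|\sum_{v\in U_j}x_v\Big|^2\in[0,q-1].$$
If some naming of the parts labels a fraction $\alpha\ge1/q$ of the vertices correctly, then $\mathrm{ov}\ge(q\alpha-1)^2/(q-1)$ by Cauchy–Schwarz. Beating a random guess by a constant therefore requires constant overlap.

**Lemma 2.1.** *If the partition is a function of a random variable $\Pi$, then $\mathbb E\,\mathrm{ov}=O\big((I(x;\Pi)+1)/n\big)$.*

*Proof.* By Hoeffding's inequality there is $c>0$ such that $\mathbb E_\mu e^{cn\cdot\mathrm{ov}}\le2^q$ for every fixed partition. The Donsker–Varadhan inequality gives $cn\,\mathbb E\,\mathrm{ov}\le I(x;\Pi)+q\ln2$. ∎

### 2.2 Models of computation

In the blackboard model, the transcript $\Pi$ determines who speaks next and what the output is. The cost is the maximum number of bits written. A message passing protocol can be run on a blackboard at no extra cost, so we prove lower bounds only for the blackboard.

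To distribute the edges at random, assign every *pair* of vertices to a uniformly random site. Making this assignment public can only help the protocol. We fix the assignment and all coins, so the protocol is deterministic. An assignment is *balanced* if each site owns at most $3n/s$ of the pairs at each vertex. A random assignment is balanced with high probability when $s\le n/\log^2n$. Let $A_i,W_i,Z_i$ be the restrictions of $A,W,Z$ to the pairs of site $i$.

The inputs whose transcript begins with $\pi$ form a product set $\prod_iR_i(\pi)$. Put
$$P(\pi\mid x)=\prod_i\Pr[A_i\in R_i(\pi)\mid x],\qquad P(\pi)=\mathbb E_\mu P(\pi\mid x).$$
A *halting rule* sees $x$, an independent coin and the transcript so far, and decides when to stop. The resulting prefix $T$ is a *halted transcript*. For some function $g\le 1$,
$$\Pr[T=\pi,\,A\mid x]=g(\pi\mid x)\prod_i\Pr[A_i\mid x]\,\mathbf 1[A_i\in R_i(\pi)].\tag{2}$$
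In particular, the $A_i$ are independent given $(x,T)$. The full transcript is a special case.

### 2.3 Concentration

We use two published results.

* [LHY18, Section 4] For each $\xi\in(0,1)$ there is $C_\xi$ with the following property. Let $X$ be a symmetric $n\times n$ matrix with independent centered entries, $|X_{vw}|\le\sigma_*$ and $\sum_w\mathbb EX_{vw}^2\le\sigma^2$. Then for $t\ge0$,
$$\Pr\big[\|X\|\ge2(1+\xi)\sigma+t\big]\le n\,e^{-t^2/(C_\xi\sigma_*^2)}.\tag{3}$$
* [Fin92] If $F_1,\dots,F_n\ge0$ are functions of independent variables, and each variable affects at most two of them, then $\mathbb E\prod_vF_v\le\prod_v\|F_v\|_2$.

**Convention.** In the rest of this section and in Sections 3.2 and 4, the assignment is balanced and $s\log^2n\le d$, unless stated otherwise. There, $o(1)$ denotes a quantity that tends to $0$ as $s\to\infty$, uniformly in $n$, $d$, the assignment and the protocol. Note that $n\ge s$ and $\lambda^2=O(1/s)$.

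By Chernoff's bound and (3), the following holds for every $x$ with probability $1-n^{-\omega(1)}$:
$$\text{all degrees in all }A_i\text{ are }O(d/s),\qquad \|W_i\|,\ \|Z_i\|=O(s^{-1/2})\ \text{ for all }i.\tag{4}$$
These quantities are always polynomially bounded. By Markov's inequality, their conditional expectations given any random variable therefore satisfy (4) as well, with probability $1-n^{-\omega(1)}$. We omit the resulting additive errors $n^{-\omega(1)}$.

### 2.4 Information complexity

A *random set of rate $\tau\le1/2$* is drawn independently of everything else, as follows. Pick $t$ uniformly in $[\tau,2\tau]$ and include each element independently with probability $t$. Conditioning on the set includes conditioning on $t$. The next lemma is the standard pinning argument.

**Lemma 2.2.** *For a finite family $Y=(Y_f)$, random variables $U,V$, and a random set $F$ of rate $\tau$,*
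$$\sum_fI(Y_f;U\mid V,F,Y_F)\le I(Y;U\mid V)/\tau.$$

*Proof.* Let $\phi(t)=I(Y_F;U\mid V,F)$ at inclusion probability $t$. Then $0\le\phi\le I(Y;U\mid V)$. Moreover $\phi'(t)=\sum_fI(Y_f;U\mid V,F,Y_{F\setminus f})$, which is at least the left side at that value of $t$. Average over $t$. ∎

**Lemma 2.3.** *For random variables $U,V$, let $\Delta=\mathbb E[W_i\mid U,V]-\mathbb E[W_i\mid V]$. Then*
$$\mathbb E\sum_v\Big(\sum_w|\Delta_{vw}|\Big)^2\le O(1/s)\sum_{f\text{ owned by }i}I(A_f;U\mid V).$$

*Proof.* Let $a_f$ and $a'_f$ be the two conditional probabilities that $f$ is an edge. Divergence dominates squared Hellinger distance, so
$$(a_f-a_f')^2\le2(a_f+a_f')\,D\big(\mathrm{Ber}(a_f)\,\|\,\mathrm{Ber}(a_f')\big).$$
Apply Cauchy–Schwarz to each row. By (4), the sum of $a_f+a'_f$ along a row is $O(d/s)$. Finally, divide by $d(1-p)$ and take expectations. ∎

**Lemma 2.4.** *Every halted transcript $T$ has the following properties.*

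1. $\sum_iI(A_i;T\mid x)\le H(T)$.
2. $I(x;A_i\mid T)=O(n/s)$ *for each $i$.*
3. *Let $J$ be a nonempty set of sites. For $i\in J$, let $\phi_i$ be a function of $(x,A_i)$ with $\mathbb E[\phi_i\mid x]=0$. Then $\mathbb E\prod_{i\in J}\mathbb E[\phi_i\mid x,T]=0$.*

*Proof.* Part 1 holds because the $A_i$ are independent given $x$. In part 3, independence given $(x,T)$ turns the expectation into $\mathbb E\prod_i\phi_i=0$.

For part 2, let $P_0$ be the law under which the entries of $A_i$ are independent $\mathrm{Ber}(p)$ variables. Compare the law of $A_i$ given $(x,T)$ with $P_0$ conditioned on $R_i(T)$, which does not depend on $x$. This gives
$$I(x;A_i\mid T)\le\mathbb E\ln\frac{\Pr[A_i\mid x]}{P_0(A_i)}-\mathbb E\ln\frac{\Pr[A_i\in R_i(\pi)\mid x]}{P_0(R_i(\pi))}\bigg|_{\pi=T}.$$
By (2), the subtracted term is a divergence: given $x$, it compares the law of $T$ with the law of $T$ when $A_i$ is drawn from $P_0$. It is therefore nonnegative. The first term is a sum over $O(n^2/s)$ pairs, each contributing at most $(p_f-p)^2/(p(1-p))=O(1/n)$. ∎

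## 3 Clustering above the threshold

### 3.1 The message passing model

**Theorem 3.1.** *Let $\rho>1$. For any distribution of the edges among $s$ sites, a message passing protocol with $O(ns\log^2n)$ bits achieves overlap $\Omega(1)$ with high probability.*

*Proof.* Limits in this proof are taken as $n\to\infty$. With high probability $x^\top x/n\to I$, and $\|Z\|\le2+o(1)$ by (3). Also $\|W-Z-\theta xx^\top/n\|=o(1)$.

We first show that $W$ has an eigenvalue bounded away from $2$. Condition on $x$ and let $y$ be its first column, normalized, so that $|y_v|=O(n^{-1/2})$. For fixed $r$, expand $y^\top Z^ry$ over walks. A walk contributes to the mean only if each of its $e$ distinct edges is used at least twice. It has at most $e+1$ vertices, so all walks of its shape contribute $O(d^{-(r-2e)/2})$. Only the doubly traversed trees survive in the limit, and they give the $r$-th moment of the semicircle law. The same count for two walks that share an edge bounds the variance by $O(1/n)$.

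For fixed $\zeta>2$, the Neumann series now gives
$$y^\top(\zeta I-Z)^{-1}y\to G(\zeta)=\tfrac12\big(\zeta-\sqrt{\zeta^2-4}\big)$$
in probability. Since $G(2)=1<\theta$, we can fix $\zeta>2$ with $\theta G(\zeta)>1$. The quadratic form $Z+\theta yy^\top-\zeta I$ is then positive at $(\zeta I-Z)^{-1}y$. Hence $\lambda_{\max}(W)\ge\zeta-o(1)$.

The coordinator runs $O(\log n)$ steps of the power method on $W+(3+\theta)I$ from a random start. In each step it sends the current vector $z$ to every site and receives $A_iz$. Rounding errors grow by a factor $n^{O(1)}$ overall, so $O(\log n)$ bits per entry suffice. With high probability the result is a unit vector $z$ with $z^\top Wz\ge(2+\zeta)/2$. Since $\|Z\|\le2+o(1)$, this forces $|x^\top z|=\Omega(\sqrt n)$.

Let $z'_v$ be $\sqrt n\,z_v$ clipped to $[-L,L]$. Clipping changes $\sum_v\sqrt n\,z_vx_v$ by at most $\sqrt q\,n/L$, so $|\sum_vz'_vx_v|=\Omega(n)$ for a large constant $L$. Put each $v$ in $U_1$ independently with probability $(1+z'_v/L)/2$, and in $U_2$ otherwise. Since $|\sum_vx_v|=o(n)$, we get $|\sum_{v\in U_1}x_v|=\Omega(n)$ with high probability. ∎

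### 3.2 The blackboard model

Both of our lower bounds rest on an estimate for a single label. Let $T$ be a halted transcript and let $v$ be an independent uniform vertex. Write $x^a$ for $x$ with $x_v$ replaced by $e_a$, and define
$$b=\mathbb E[x_v\mid x_{-v},T],\qquad h_i=\mathbb E[(Z_ix)_v\mid x,T],\qquad Q=\sum_i|h_i|^2,\qquad \gamma_a=\frac{g(T\mid x^a)}{g(T\mid x)}.$$
The conditional expectations are taken for each fixed $v$. Since the labels are independent, (1) gives
$$I(x;T)\le\sum_wI(x_w;T\mid x_{-w})\le n\|b\|_2^2.\tag{5}$$

The vector $(Z_ix)_v$ is a sum of independent centered terms of size $O(s^{-1/2})$ and total variance $O(1/s)$. The inequalities of Bernstein and Jensen give
$$\|h_i\|_8=O(s^{-1/2}),\qquad\|Q\|_4=O(1).\tag{6}$$

**Lemma 3.2.** *If $\mathbb E|\gamma_a-1|=o(1)$ for every $a$, then*
$$\|b\|_2\le\theta\sqrt{\mathbb EQ}+O(\|Q\|_2)+o(1).$$
*The constant in $O(\cdot)$ does not depend on the halting rule.*

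*Proof.* The likelihood ratio of $A_i$ under $x^a$ against $x$ is
$$L_{ia}=\prod_{w:\ vw\text{ owned by }i}\big(1+c_{vw}\,\theta\langle e_a-x_v,x_w\rangle Z_{vw}\big),\qquad c_{vw}=\frac{p(1-p)}{p_{vw}(1-p_{vw})}=1+O(\lambda).$$
Expand the product. Its terms are orthogonal given $x$, and the linear terms have total variance $O(1/s)$. So $L_{ia}$ equals $1+\theta\langle e_a-x_v,(Z_ix)_v\rangle$ plus a centered remainder of variance $O(1/s^2+\lambda^2/s)=O(1/s^2)$. Therefore
$$y_{ia}:=\mathbb E[L_{ia}\mid x,T]-1=\theta\langle e_a-x_v,h_i\rangle+r_{ia},\qquad\mathbb Er_{ia}^2=O(1/s^2).$$
By Lemma 2.4(3), the $r_{ia}$ for different $i$ are orthogonal. Hence the variable
$$N=\sum_a\Big(\Big|\sum_ir_{ia}\Big|+\sum_ir_{ia}^2+|\gamma_a-1|\Big)$$
has mean $o(1)$.

By (2), the posterior probability of label $e_a$ given $(x_{-v},T)$ is proportional to $e^{\ell_a}:=\gamma_a\prod_i(1+y_{ia})$. Thus $b=\Psi(\ell)$, where
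$$\Psi(\ell)=\sum_ae_ae^{\ell_a}\Big/\sum_ae^{\ell_a}.$$
The map $\Psi$ has bounded first and second derivatives, and it is unchanged when a constant is added to all $\ell_a$. If $\ell_a=\langle e_a,z\rangle$, then $\Psi(\ell)=z+O(|z|^2)$.

Let $\mathcal B$ be the event that some $|y_{ia}|$ or some $|\gamma_a-1|$ exceeds $1/2$. By (6) and Markov's inequality, $\Pr[\mathcal B]=o(1)$. Put $h=\sum_ih_i$. Outside $\mathcal B$ we have $\ell_a=\theta\langle e_a-x_v,h\rangle+O(Q+N)$. Since $b$ is bounded,
$$|b|\le\theta|h|+O\big(|h|^2+Q+\min(N,1)+\mathbf 1_{\mathcal B}\big).$$
Lemma 2.4(3) gives $\|h\|_2^2=\mathbb EQ$. It remains to show that $\|h\|_4^2=O(\|Q\|_2)$.

Fix one coordinate, and let $\pi_j$ be the sum over $i$ of the $j$-th powers of that coordinate of $h_i$. By Lemma 2.4(3), the fourth elementary symmetric polynomial of these $s$ numbers has mean zero. Newton's identity gives
$$\mathbb E\pi_1^4=\mathbb E\big[6\pi_1^2\pi_2-3\pi_2^2-8\pi_1\pi_3+6\pi_4\big]\le\mathbb E\big[6\pi_1^2Q+8|\pi_1|Q^{3/2}+3Q^2\big].$$
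By Hölder's inequality, $X=\|\pi_1\|_4/\|Q\|_2^{1/2}$ satisfies $X^4\le6X^2+8X+3$. Hence $X\le3$. ∎

**Theorem 3.3.** *For all $\rho,\eta>0$ there is $c>0$ such that the following holds for large $n$ and $s\le d/\log^2n$. If the edges are distributed at random, every blackboard protocol with at most $cns$ bits has expected overlap at most $\eta$.*

*Proof.* We may fix a balanced assignment. Take $T=\Pi$, so that $\gamma_a=1$. Apply Lemma 2.3 with $U=\Pi$ and $V=x$. The edges are independent given $x$, so Lemma 2.4(1) yields
$$n\,\mathbb EQ\le O(1/s)\sum_iI(A_i;\Pi\mid x)=O(cn).$$
By (6), $\|Q\|_2\le\|Q\|_1^{1/3}\|Q\|_4^{2/3}=O(c^{1/3})$. Lemma 3.2 and (5) give $I(x;\Pi)\le(O(c^{2/3})+o(1))n$.

Lemma 2.1 now proves the claim for small $c$ and all $s$ above a constant $s_1(\eta)$. For smaller $s$, use $I(x;\Pi)\le cs_1n$ instead. ∎

## 4 Clustering below the threshold

**Theorem 4.1.** *Let $\rho<1$ and $\eta>0$. There is $s_0$ such that the following holds for large $n$, all $\log^3n\le d\le n/2$ and all $s\ge s_0$. If the edges are distributed at random among $s$ sites, every blackboard protocol with at most $nd/s_0$ bits has expected overlap at most $\eta$.*

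We prove a stronger statement, which holds for every balanced assignment.

**Proposition 4.2.** *Under the convention of Section 2.3, if $\rho<1$ and the protocol uses at most $nd/s$ bits, then $I(x;\Pi)=o(n)$.*

To deduce the theorem, merge the sites into $s_0$ groups of nearly equal size. A pair falls in a given group with probability at most $2/s_0$, so the merged assignment is balanced with high probability. Also $s_0\log^2n\le d$ for large $n$. Proposition 4.2 for $s_0$ sites and Lemma 2.1 then give the theorem, provided $s_0$ is large enough.

### 4.1 Halting the protocol

Fix a constant $\delta\in(0,1)$, to be chosen later. The $o(1)$ terms below may depend on $\delta$, but the constants in $O(\cdot)$ do not. Pad the transcript so that it consists of $K\le d/(s\delta)+1$ blocks of $B=\lceil\delta n\rceil$ bits. Define
$$\Lambda(x,\pi)=\ln\frac{P(\pi\mid x)}{P(\pi)}.$$
Draw $\Theta$ uniformly from $[\delta n,2\delta n]$. Halt at the end of the first block at which $\Lambda\ge\Theta$, or at the end of the transcript if there is none. Call the result $T$. Its entropy is $O(nd/s)$.

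Let $S$ be a random set of vertices of rate $s^{-1/4}$. Define a common estimate of the labels, and its strength, by
$$\mathcal G=(T,S,x_S),\qquad u=\mathbb E[x\mid\mathcal G],\qquad\kappa=|u|^2/n\le q.$$

**Lemma 4.3.** *This halting rule has the following properties.*

1. $\mathbb E|\gamma_a-1|=o(1)$ *for every $a$.*
2. $\mathbb E\kappa^2\le6q\delta\,\mathbb E\kappa+o(1)$.
3. $I(x;\Pi)\le I(x;T)+\frac{\ln q}{\delta}\big(I(x;T)+1\big)$.

*Proof.* We use the fact that a log-likelihood ratio $\ln(P/P')$ has negative part of mean at most $1$ under $P$.

*Part 1.* Draw the full transcript given $x$, and let $\Pi_j$ be its first $j$ blocks. By (2),
$$\mathbb E|\gamma_a-1|\le\mathbb E\sum_j\big|g(\Pi_j\mid x^a)-g(\Pi_j\mid x)\big|.$$
This is at most twice the probability that the rules for $x$ and $x^a$ halt this transcript at different blocks. They can do so only if $\Theta$ lies between $\Lambda(x,\Pi_j)$ and $\Lambda(x^a,\Pi_j)$ for some $j$.

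The difference of those two numbers is $\ln\big(P(\Pi_j\mid x)/P(\Pi_j\mid x^a)\big)$. By data processing, its mean is at most the divergence between the laws of row $v$ under $x$ and $x^a$, which is $O(1)$. Its mean absolute value is therefore $O(1)$ too. Hence $\mathbb E|\gamma_a-1|=O(K/(\delta n))=o(1)$, because $d\le n$.

*Part 2.* Let $\nu_\pi(x)=\mu(x)e^{\Lambda(x,\pi)}$, which is a probability distribution. Write $\mathcal L(x\mid\cdot)$ for a conditional law. Since $\mu$ is a product measure, (1) gives
$$\frac{n\kappa}{2q}\le D\big(\mathcal L(x\mid\mathcal G)\,\|\,\mu\big)=\mathbb E[\Lambda(x,T)\mid\mathcal G]+D\big(\mathcal L(x\mid\mathcal G)\,\|\,\nu_T\big).\tag{7}$$
The last term is nonnegative, and its mean is
$$I(x;S,x_S\mid T)+\mathbb E\,D\big(\mathcal L(x\mid T)\,\|\,\nu_T\big).$$
The first summand is at most $\mathbb E|S|\ln q=o(n)$. For the second, $g\le1$ implies that the density of $\mathcal L(x\mid T=\pi)$ with respect to $\nu_\pi$ is at most $P(\pi)/\Pr[T=\pi]$. Jensen's inequality bounds this summand by $\ln\sum_\pi P(\pi)=\ln K$, where $\pi$ ranges over prefixes made of $1$ to $K$ blocks.

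Block $j$ increases $\Lambda$ by at most $\ln\big(P(\Pi_{j-1})/P(\Pi_j)\big)$. This exceeds $\delta n$ with probability at most $2^Be^{-\delta n}$. Before the last block of $T$ we have $\Lambda\le2\delta n$, and always $\Lambda\le n\ln q$. A union bound over the blocks gives $\mathbb E(\Lambda(x,T)-3\delta n)_+=o(n)$.

Now (7) yields $\mathbb E(\kappa-6q\delta)_+=o(1)$. Part 2 follows from $\kappa^2\le6q\delta\kappa+q(\kappa-6q\delta)_+$.

*Part 3.* Let $\alpha=\Pr[T\ne\Pi]$. On this event $\Lambda(x,T)\ge\delta n$, so $\mathbb E\Lambda(x,T)\ge\alpha\delta n-1$. The identity in (7), with $T$ in place of $\mathcal G$, shows that $\mathbb E\Lambda(x,T)\le I(x;T)$. Finally, $I(x;\Pi)\le I(x;T)+\alpha n\ln q$. ∎

### 4.2 Reduction to a matrix product

The next lemma shows that the transcript says almost nothing about $Z_ix$ beyond what it says about $Z_iu$. It is where the bound on communication enters the recursion.

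**Lemma 4.4.** $\displaystyle\sum_i\mathbb E\,\big|\mathbb E[Z_i\mid x,T]\,(x-u)\big|^2=O(ns^{-1/4}).$

*Proof.* Each row of $\mathbb E[W_i\mid x](x-u)$ has norm $O(1/s)$. We may therefore replace $Z_i$ by $W_i$, at a total cost of $O(n/s)$.

Fix $i$, and let $F$ be a random set of its pairs of rate $\tau=s^{-1/2}$. Define
$$\mathcal H=(T,F,A_F),\qquad M=\mathbb E[W_i\mid\mathcal H],\qquad\Delta=\mathbb E[W_i\mid\mathcal H,x]-M,\qquad u'=\mathbb E[x\mid\mathcal H,S,x_S].$$
We have $\mathbb E[W_i\mid x,T]=\mathbb E[M+\Delta\mid x,T,S]$, and $x-u$ is a function of $(x,T,S)$. By Jensen's inequality it suffices to bound the mean squares of the three terms in
$$(M+\Delta)(x-u)=\Delta(x-u)+M(u'-u)+M(x-u').$$

*First term.* Lemmas 2.2 and 2.4(2) give $\sum_fI(A_f;x\mid\mathcal H)=O(n/(s\tau))$. The rows of $x-u$ are bounded, so Lemma 2.3 gives $\mathbb E|\Delta(x-u)|^2=O(n/(s^2\tau))$. The sum over sites is $O(ns^{-1/2})$.

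*Second term.* By (1), Lemma 2.2 applied to the labels, and Lemma 2.4(2),
$$\mathbb E|u'-u|^2\le2q\sum_wI(x_w;A_i\mid\mathcal G)\le2q\,s^{1/4}\,I(x;A_i\mid T)=O(ns^{-3/4}).$$
By (4), $\|M\|^2=O(1/s)$. The sum over sites is $O(ns^{-3/4})$.

*Third term.* The matrix $Mu'$ is the best mean-square predictor of $Mx$ from $(\mathcal H,S,x_S)$. Compare it with the predictor whose row $v$ is $t^{-1}\sum_{w\in S}M_{vw}x_w$, where $t\ge s^{-1/4}$ is the inclusion probability of $S$. Since $S$ is independent of $(x,\mathcal H)$,
$$\mathbb E|M(x-u')|^2\le q\,s^{1/4}\,\mathbb E|M|^2.\tag{8}$$

By Jensen's inequality, $\mathbb E|M|^2\le\mathbb E|M+\Delta|^2$. The pairs in $F$ contribute $O(\tau n/s)$ to the right side, because $\mathbb EW_f^2=1/n$. A pair $f\notin F$ is independent of $A_F$ given $x$. By Pinsker's inequality, it contributes
$$O(1/n^2)+O(1/d)\cdot I(A_f;T\mid x,A_F).$$
Lemma 2.2 bounds the sum of these informations, averaged over $F$, by $I(A_i;T\mid x)/\tau$. Summing over sites with Lemma 2.4(1), we obtain
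$$\sum_i\mathbb E|M|^2=O\Big(\tau n+1+\frac{H(T)}{\tau d}\Big)=O(ns^{-1/2}).$$
By (8), the third term contributes $O(ns^{-1/4})$ in total. ∎

The estimate $u$ depends on the graph, so we need a bound on $Z_iu$ that is uniform over all candidates. Let $\mathcal Z$ be the set of $n\times(q-1)$ matrices whose rows have norm at most $\sqrt q$, and put $Y_v(z)=\sum_i|(Z_iz)_v|^2$.

**Lemma 4.5.** *For every $x$,*
$$\mathbb E\Big[\max_{z\in\mathcal Z}\sum_v\big(Y_v(z)-|z|^2/n\big)_+\ \Big|\ x\Big]=o(n).$$

*Proof.* Round each row of $z$ to a $(1/s)$-net of the ball of radius $\sqrt q$. The rounded matrices form a set $\mathcal N$ with $\ln|\mathcal N|=O(n\ln s)$. Under (4), rounding changes the sum over $v$ by $O(n/s)$.

Under (4) we also have $|(Z_iz)_v|\le L\sqrt d/s$ for all $i,v,z$, where $L$ is a constant. We may therefore replace $Y_v(z)$ by
$$Y'_v(z)=\sum_i\min\big\{|(Z_iz)_v|^2,\ L^2d/s^2\big\}.$$

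Fix $z\in\mathcal N$. Bernstein's inequality gives
$$\Pr\big[|(Z_iz)_v|>y\big]\le2q\exp\big(-\Omega(\min\{sy^2,\,y\sqrt d\})\big).$$
For $y\le L\sqrt d/s$ the exponent is $-\Omega(sy^2)$. So $Y'_v(z)$ is a sum of $s$ independent subexponential variables, each of scale $O(1/s)$. For large $s$, the variable $X_v(z)=(Y'_v(z)-\mathbb EY'_v(z))_+$ consequently satisfies $\mathbb Ee^{2\sqrt s\,X_v(z)}=O(1)$.

Each pair of vertices affects only two of the $X_v(z)$. Finner's inequality gives $\mathbb E\exp\big(\sqrt s\sum_vX_v(z)\big)\le e^{O(n)}$. Hence
$$\mathbb E\max_{z\in\mathcal N}\sum_vX_v(z)\le\frac{\ln|\mathcal N|+O(n)}{\sqrt s}=o(n).$$
Finally, $\mathbb EY'_v(z)\le\mathbb EY_v(z)\le(1+O(\lambda))|z|^2/n$. ∎

### 4.3 The lower bound

*Proof of Proposition 4.2.* For the uniform vertex $v$, write
$$h_i=\mathbb E[(Z_iu)_v\mid x,T,S]+\big(\mathbb E[Z_i\mid x,T](x-u)\big)_v.$$
Let $E_2$ be the sum over $i$ of the squared norms of the second terms, and let
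$$E_1=\mathbb E\big[(Y_v(u)-\kappa)_+\mid x,T,S\big].$$
By Lemmas 4.4 and 4.5, both $E_1$ and $E_2$ have mean $o(1)$. Jensen's inequality and the triangle inequality give $\sqrt Q\le\sqrt{\kappa+E_1}+\sqrt{E_2}$. It follows that $\|(Q-\kappa)_+\|_1=o(1)$. Interpolating with (6) gives $\|(Q-\kappa)_+\|_2=o(1)$ as well.

Put $m=\mathbb E\kappa$. Using Lemma 4.3(2), we obtain
$$\mathbb EQ\le m+o(1),\qquad\|Q\|_2\le\sqrt{6q\delta m}+o(1).$$
Lemma 3.2 applies by Lemma 4.3(1). It gives
$$\|b\|_2\le(\theta+L\sqrt\delta)\sqrt m+o(1),\tag{9}$$
where $L$ depends only on $q$ and $\rho$.

If $v\notin S$, then $u_v=\mathbb E[b\mid\mathcal G]$. Therefore
$$m\le\|b\|_2^2+q\Pr[v\in S]=\|b\|_2^2+o(1).\tag{10}$$
Since $\theta<1$, we can choose $\delta$ so that $\theta+L\sqrt\delta<1$. Then (9) and (10) force $\|b\|_2=o(1)$. By (5) we get $I(x;T)=o(n)$, and by Lemma 4.3(3) we get $I(x;\Pi)=o(n)$. ∎

**Corollary 4.6.** *Let $\rho<1$ and $\eta>0$. Suppose an algorithm makes $R$ passes over the edges in uniformly random order, uses $\mathsf S$ bits of memory, and achieves expected overlap greater than $\eta$. Then $R\,\mathsf S=\Omega(nd)$.*

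*Proof.* Distribute the edges at random among $s_0$ sites, and let each site order its edges at random. The concatenation is a uniformly random order. The sites simulate the algorithm by writing its memory on the blackboard $s_0R$ times. Apply Theorem 4.1. ∎

For $\rho>1$, the algorithm of Theorem 3.1 runs in $O(\log n)$ passes with $O(n\log n)$ bits. The threshold is therefore sharp for streaming too.

## 5 Near-optimal normalized cuts

Let $\mathrm{vol}(U)$ be the sum of the degrees in $U$. The normalized cut of a partition into $k$ nonempty parts, which is the objective used in the experiments of [CSWZ16], is
$$\mathrm{ncut}=\frac12\sum_{j=1}^k\frac{|E(U_j,[n]\setminus U_j)|}{\mathrm{vol}(U_j)}.$$
We first check that minimizing it recovers the communities well below the threshold. Limits in this section are taken as $n\to\infty$.

**Lemma 5.1.** *There is an absolute constant $C_0$ such that the following holds with high probability when $C_0(\ln q)/q\le\rho\le1$. Every partition into $q$ parts whose normalized cut is within a factor $1+\lambda/8$ of optimal has overlap at least $(q-1)/2$.*

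*Proof.* The constants in $O(\cdot)$ are absolute in this proof. Put $\beta=\sqrt{(1-p)/d}$, so that $\lambda=\theta\beta$. With high probability all degrees are $(1+o(1))d$, and $\|W\|\le3+o(1)$. For any set $U$,
$$\mathbf 1_U^\top A\mathbf 1_U=p|U|(|U|-1)+d\beta\,\mathbf 1_U^\top W\mathbf 1_U,\qquad\mathrm{vol}(U)=p|U|(n-1)+d\beta\,\mathbf 1_U^\top W\mathbf 1.$$
Over the parts of a partition, $\sum_j|\mathbf 1_{U_j}^\top W\mathbf 1|\le n\|W\|$. It follows that
$$\sum_j\frac{p|U_j|(|U_j|-1)}{\mathrm{vol}(U_j)}=1\pm O(\beta),$$
and hence
$$2\,\mathrm{ncut}=q-\sum_j\frac{\mathbf 1_{U_j}^\top A\mathbf 1_{U_j}}{\mathrm{vol}(U_j)}=q-1-\beta\Big(\theta\cdot\mathrm{ov}+\sum_j\frac{\mathbf 1_{U_j}^\top Z\mathbf 1_{U_j}}{|U_j|}\pm O(1)\Big).$$

There are at most $\exp(\alpha n\ln(e/\alpha))$ sets of size $\alpha n$. By Bernstein's inequality and a union bound, with high probability every set $U$ of any size $\alpha n$ satisfies
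$$\frac{|\mathbf 1_U^\top Z\mathbf 1_U|}{|U|}=O\Big(\sqrt{\alpha\ln(e/\alpha)}+\frac{\ln n}{\sqrt d}\Big).$$
The last term is $o(1)$. By Cauchy–Schwarz, the sum over the parts is $O(\sqrt{q\ln q})$. So every partition satisfies
$$2\,\mathrm{ncut}=q-1-\lambda\cdot\mathrm{ov}\pm O\big(\beta\sqrt{q\ln q}\big).$$

The planted partition has overlap $q-1$, and $2\,\mathrm{ncut}\le q$ always. A partition within a factor $1+\lambda/8$ of optimal therefore has
$$\mathrm{ov}\ge q-1-q/8-O\big(\sqrt{q\ln q}/\theta\big).$$
This is at least $(q-1)/2$ when $C_0$ is large. ∎

In this range of $\rho$, the sites can send all their edges with $O(nd\log n+s)$ bits and obtain constant overlap. This is the tightness claimed in Section 1.1.

**Theorem 5.2.** *Fix a sufficiently large $k$, and let $n^{-1/2}\le\varepsilon\le\log^{-2}n$. Consider finding, with probability $2/3$, a $(1+\varepsilon)$-approximate $k$-way normalized cut of an unweighted graph without isolated vertices. If $s$ exceeds a constant depending on $k$, this requires $\Omega(n/\varepsilon^2)$ bits in both models. It can be done with $\tilde O(n/\varepsilon^2+s)$ bits in the blackboard model and with $\tilde O(n/\varepsilon^2+ns)$ bits in the message passing model.*

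*Proof.* For the lower bound, take the block model with $q=k$, $\rho=1/2$ and $d=1/(256\varepsilon^2)$. Then $\log^3n\le d\le n/2$ for large $n$, and $\varepsilon\le\lambda/8$. By Lemma 5.1, a correct protocol has expected overlap at least $1/4$. Theorem 4.1 gives the bound $\Omega(nd)=\Omega(n/\varepsilon^2)$.

The upper bounds follow from known results. The protocols of [CSWZ16, Section 3] produce a constant-factor spectral sparsifier with $\tilde O(n+s)$ bits on a blackboard and $\tilde O(ns)$ bits by message passing. In the second case, the coordinator sparsifies it again to $\tilde O(n)$ edges and sends it to every site.

Every site now knows all effective resistances up to a constant factor, and it samples its own edges accordingly. By [SS11], $O(n\log n/\varepsilon^2)$ sampled edges in total form a $(1\pm\varepsilon/10)$ spectral sparsifier with high probability. This preserves every cut and every degree to the same accuracy. An optimal partition of the sparsifier, found by exhaustive search, is then a $(1+\varepsilon)$-approximation. ∎

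## References

[ACK+16] A. Andoni, J. Chen, R. Krauthgamer, B. Qin, D. P. Woodruff, Q. Zhang. On sketching quadratic forms. ITCS 2016.

[AS18] E. Abbe, C. Sandon. Proof of the achievability conjectures for the general stochastic block model. *Comm. Pure Appl. Math.*, 2018.

[BGM+16] M. Braverman, A. Garg, T. Ma, H. L. Nguyen, D. P. Woodruff. Communication lower bounds for statistical estimation problems via a distributed data processing inequality. STOC 2016.

[BMNN16] J. Banks, C. Moore, J. Neeman, P. Netrapalli. Information-theoretic thresholds for community detection in sparse networks. COLT 2016.

[BMR21] J. Banks, S. Mohanty, P. Raghavendra. Local statistics, semidefinite programming, and community detection. SODA 2021.

[BN11] F. Benaych-Georges, R. R. Nadakuditi. The eigenvalues and eigenvectors of finite, low rank perturbations of large random matrices. *Adv. Math.*, 2011.

[CKST19] C. Carlson, A. Kolla, N. Srivastava, L. Trevisan. Optimal lower bounds for sketching graph cuts. SODA 2019.

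[CMW20] M. Celentano, A. Montanari, Y. Wu. The estimation error of general first order methods. COLT 2020.

[CSWZ16] J. Chen, H. Sun, D. P. Woodruff, Q. Zhang. Communication-optimal distributed clustering. NIPS 2016. arXiv:1702.00196.

[CWWZ26] V. Cohen-Addad, L. Wang, D. P. Woodruff, S. Zhou. Distributed algorithms for Euclidean clustering. arXiv:2603.08615.

[DKMZ11] A. Decelle, F. Krzakala, C. Moore, L. Zdeborová. Asymptotic analysis of the stochastic block model for modular networks and its algorithmic applications. *Phys. Rev. E*, 2011.

[Fin92] H. Finner. A generalization of Hölder's inequality and some probability inequalities. *Ann. Probab.*, 1992.

[HOW18] Y. Han, A. Özgür, T. Weissman. Geometric lower bounds for distributed parameter estimation under communication constraints. COLT 2018.

[HS17] S. B. Hopkins, D. Steurer. Efficient Bayesian estimation from few samples: community detection and related problems. FOCS 2017.

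[LHY18] R. Latała, R. van Handel, P. Youssef. The dimension-free structure of nonhomogeneous random matrices. *Invent. Math.*, 2018.

[Mas14] L. Massoulié. Community detection thresholds and the weak Ramanujan property. STOC 2014.

[MNS18] E. Mossel, J. Neeman, A. Sly. A proof of the block model threshold conjecture. *Combinatorica*, 2018.

[Mon08] A. Montanari. Estimating random variables from random sparse observations. *Eur. Trans. Telecommun.*, 2008.

[NN12] R. R. Nadakuditi, M. E. J. Newman. Graph spectra and the detectability of community structure in networks. *Phys. Rev. Lett.*, 2012.

[RT12] P. Raghavendra, N. Tan. Approximating CSPs with global cardinality constraints using SDP hierarchies. SODA 2012.

[RWYZ21] C. Rashtchian, D. P. Woodruff, P. Ye, H. Zhu. Average-case communication complexity for statistical problems. COLT 2021.

[SS11] D. A. Spielman, N. Srivastava. Graph sparsification by effective resistances. *SIAM J. Comput.*, 2011.

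[SW25] Y. Sohn, A. S. Wein. Sharp phase transitions in estimation with low-degree polynomials. STOC 2025.
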